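# Hyperbolicity of the coned-off marking graph for finite-type Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ragosta proved that an irreducible finite-type Artin group modulo its center acts geometrically on a marking graph. We show that, in rank at least three and outside types $E_7$ and $E_8$, this graph becomes Gromov hyperbolic when the markings sharing a base element are coned off. Equivalently, the complex of irreducible parabolic subgroups is hyperbolic. This was known in types $A_n$ and $B_n$, and we prove it in types $D_n$, $E_6$, $F_4$, $H_3$ and $H_4$. In the four exceptional types it comes from an action on a CAT$(-1)$ space.

## 1. Introduction

Braid groups are both mapping class groups and finite-type Artin groups. A recurring question is how much of their geometry persists in the other finite types, where no surface is available. Two results of Masur and Minsky underlie that geometry. First, a mapping class group acts geometrically on its marking graph [MM00]. Second, the curve graph is hyperbolic [MM99]. Up to quasi-isometry, the curve graph is obtained from the marking graph by coning off the markings that contain each curve.

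Let $A_\Gamma$ be an irreducible finite-type Artin group. Cumplido, Gebhardt, González-Meneses and Wiest introduced a substitute for the curve graph, the complex of irreducible parabolic subgroups $C_{parab}$ [CGGW]. Ragosta built a marking graph $\mathcal W$ from it and proved the analogue of the first result: $A_\Gamma/Z(A_\Gamma)$ acts geometrically on $\mathcal W$ [Rag, Theorem A]. We add the analogue of the second. Let $\widehat{\mathcal W}$ be obtained from $\mathcal W$ by adding, for each vertex $P$ of $C_{parab}$, a vertex joined to all markings with $P$ in their base.

**Theorem A.** *Let $A_\Gamma$ be an irreducible finite-type Artin group of rank at least three, not of type $E_7$ or $E_8$. Then $\widehat{\mathcal W}$ is hyperbolic and is quasi-isometric to $C_{parab}$.*

The quasi-isometry follows quickly from Ragosta's theorem. The content is the hyperbolicity of $C_{parab}$, an open problem discussed in [CGGW, CW19, Rag]. In type $A_n$ this is the theorem of Masur and Minsky, and in type $B_n$ it is due to Calvez and Cisneros de la Cruz [CC]. In both cases $C_{parab}$ is the curve graph of a punctured disk. The additional length graph of Calvez and Wiest is hyperbolic in every type [CW17], but it is not known to be quasi-isometric to $C_{parab}$. We prove the following.

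**Theorem B.** *The complex $C_{parab}$ is hyperbolic in types $D_n$ $(n\ge4)$, $E_6$, $F_4$, $H_3$ and $H_4$.*

In type $D_4$ the group modulo its center is a mapping class group [LP], and we claim no novelty there. To our knowledge the other cases are new.

### 1.1. Further results and an outline of the proof

#### 1.1.1. Type $D_n$

Following Allcock [All02], we regard these groups as orbifold braid groups. Then $C_{parab}$ is quasi-isometric to a coned-off bundle of trees over a curve graph. We study this bundle using the ladders of Mitra [Mit] and Mj–Sardar [MS]. The new observation is that every ladder lifts isomorphically to the surviving curve graph of a punctured sphere, which is known to be hyperbolic.

#### 1.1.2. The exceptional types

Let $M$ be the projectivized complement of the reflection arrangement. Its fundamental group has finite index in $A_\Gamma/Z(A_\Gamma)$. Couwenberg, Heckman and Looijenga gave $M$ a family of incomplete complex hyperbolic metrics depending on a parameter $\kappa$ [CHL].

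**Theorem C.** *In types $E_6$, $F_4$, $H_3$ and $H_4$, give $M$ the metric with $\kappa=1/2$. The completion $X$ of its universal cover is CAT$(-1)$, and $C_{parab}$ is quasi-isometric to the space obtained from $X$ by coning off a family of convex subsets.*

The idea of completing such universal covers comes from work of Allcock, Carlson and Toledo [ACT, All13]. We choose $\kappa=1/2$ because every singularity of $X$ is then modelled on a product of cones of complex dimension at most two. A theorem of Panov and Petrunin [PP] applies to those cones.

#### 1.1.3. What is not proved

In types $E_7$ and $E_8$ the construction produces cones of higher dimension, which we cannot show to be CAT$(0)$. These two types remain open. We also do not prove acylindricity or hierarchical hyperbolicity.

#### 1.1.4. Structure of the paper

Section 2 collects background and deduces Theorem A from Theorem B. Section 3 treats type $D_n$. Section 4 studies the model cones, Section 5 locates them at the boundary of $M$, and Section 6 proves Theorem C.

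## 2. Background

### 2.1. Coarse geometry

**Lemma 2.1.** *Let a group act on two connected graphs, each with finitely many orbits of vertices and edges. Suppose that every vertex stabilizer of either graph has bounded orbits in the other. Then the graphs are quasi-isometric.*

*Proof.* Choose vertex orbit representatives $v_i$ in one graph and a vertex $w$ in the other, and send $gv_i$ to $gw$. This map is well defined up to bounded error. It is coarsely Lipschitz because there are finitely many orbits of edges. The same construction in the other direction gives a coarse inverse. ∎

**Theorem 2.2** ([Bow, Proposition 3.1]). *Suppose that each pair $x,y$ of vertices of a connected graph lies in a connected subgraph $\mathcal L(x,y)$. Suppose that for some $k$, each $\mathcal L(x,y)$ lies in the $k$-neighborhood of $\mathcal L(x,z)\cup\mathcal L(z,y)$ for all $z$, and has diameter at most $k$ when $d(x,y)\le1$. Then the graph is hyperbolic.*

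**Theorem 2.3** ([KR, Proposition 2.6]). *Coning off a family of uniformly quasiconvex subsets of a hyperbolic geodesic space gives a hyperbolic space.*

### 2.2. Parabolic subgroups and markings

The vertices of $C_{parab}$ are the proper irreducible parabolic subgroups $P$ of $A_\Gamma$. Each has a canonical generator $z_P$ of its center, and $P,Q$ are adjacent when $z_P,z_Q$ commute. This holds as soon as nonzero powers of them commute [CGGW, Lemma 4.6]. We work with the 1-skeleton. It has finitely many orbits of edges [CGGW], and it is connected in rank $n\ge3$ [CW19].

A marking consists of a maximal simplex of $C_{parab}$, called its base, together with transverse data. Every maximal simplex is the base of some marking [Rag].

*Proof of Theorem A from Theorem B.* By [Rag, Theorem A], $\widehat{\mathcal W}$ is connected and has finitely many orbits of edges. Its vertex stabilizers in $A_\Gamma/Z(A_\Gamma)$ are finite groups and the vertex stabilizers of $C_{parab}$. Lemma 2.1 gives the quasi-isometry. Hyperbolicity follows from [MM99], [CC] and Theorem B. ∎

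### 2.3. The wonderful model

Let the Coxeter group $W$ act on $V=\mathbb C^n$, and let $M\subset\mathbb P(V)$ be the complement of the mirrors. The group $G=\pi_1(M)$ is the pure Artin group modulo $\langle\Delta^2\rangle$, so it has finite index in $A_\Gamma/Z(A_\Gamma)$.

A *root subspace* is a subspace $R$ that is spanned by roots and whose roots form an irreducible system. Write $h_R$ for its Coxeter number and $\pi_R$ for the orthogonal projection onto it.

The wonderful model $\overline M$ [DP] is a smooth compactification of $M$. Its boundary has normal crossings, with one component $\partial_R$ for each root subspace $R\neq V$. We set $\partial_V=\overline M$ and use two standard facts.

**Strata.** Boundary components meet exactly when their subspaces are *nested*. This means that pairwise incomparable members are orthogonal and are the irreducible components of their sum. In particular, that sum is a proper subspace. If $R_1,\dots,R_j\subsetneq L$ are such incomparable members, then $\partial_L\cap\bigcap\partial_{R_i}$ is a product of wonderful models of the arrangements induced in the $R_i$, in $L^\perp$, and in $L\ominus\sum R_i$. In a space $K$ of dimension at most two, the model is $\mathbb P(K)$.

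**Charts.** For $x\in\overline M$ let $\mathcal N=\{R: x\in\partial_R\}$. Let $V_R\ne0$ be the orthogonal complement in $R$ of the smaller members of $\mathcal N$, so that $V=\bigoplus V_R$. Near $x$ there are coordinates $t_R\in\mathbb C$ for $R\neq V$, and $u_R$ in an affine hyperplane of $V_R$. They represent the point $[z]$, where
$$z=\sum_{R\in\mathcal N}s_Ru_R,\qquad s_R=\prod_{R\subseteq R'\neq V}t_{R'}.$$
The divisor $\partial_R$ is $\{t_R=0\}$, and $t_R\,\partial z/\partial t_R=\pi_Rz$. If $R$ is the smallest member of $\mathcal N$ containing a root $\alpha$, then the linear form $\alpha(z)$ is $s_R$ times a unit.

Fix small compatible regular neighborhoods $N_R$ of the boundary components. We use the projectivized form of a theorem of Davis and Huang.

**Theorem 2.4** ([DH, Main Theorem]). *The components of the preimages in $\widetilde M$ of the sets $N_R\cap M$ can be indexed $G$-equivariantly as $N_P$, where $P$ ranges over the vertices of $C_{parab}$. If $N_P$ meets $N_Q$, then $P$ and $Q$ are equal or adjacent. Every nonempty intersection $M\cap\bigcap N_{R_i}$ is $\pi_1$-injective in $M$.*

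The meridian $\tau_P\in G$ of $N_P$ is the image of $z_P$ or $z_P^2$. It is central in the stabilizer of $P$.

## 3. Trees and ladders in type $D_n$

### 3.1. Two bundles of trees

Let $n\ge4$. Let $S$ be a sphere with punctures $c_1,\dots,c_n,\infty$, and let $\mathcal B$ be its curve graph, which is connected and hyperbolic. Fix $p\in S$. The *surviving curve graph* $\mathcal C^s$ is spanned by the curves of $S-\{p\}$ that remain essential in $S$. It is hyperbolic by a theorem of Gültepe, Leininger and Pho-On [GLP].

For a vertex or edge $\sigma$ of $\mathcal B$, let $\hat T_\sigma$ be the tree dual to the preimage of $\sigma$ in the universal cover of $S$. For $c\in\sigma$ there is a collapse map $\hat T_\sigma\to\hat T_c$. By [KLS, Theorem 7.1], $\mathcal C^s$ has the following description.

- Its vertices are the pairs $(c,v)$, where $v$ is a vertex of $\hat T_c$.
- Its *vertical* edges are the edges of the trees $\hat T_c$.
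- If $\sigma=\{c,c'\}$ is an edge, each vertex of $\hat T_\sigma$ gives a *horizontal* edge between its images in $\hat T_c$ and $\hat T_{c'}$. We call that vertex a *witness* for the edge.

Fill in each $c_i$ as a cone point of order two. This gives a hyperbolic orbifold $\mathcal O$ with one cusp and with universal cover $\mathbb H^2$. Let $J$ be the kernel of $\pi_1(S,p)\to\pi_1^{orb}(\mathcal O)$, acting on curves by point pushing. Then $T_\sigma=\hat T_\sigma/J$ is the tree dual to the preimage of $\sigma$ in $\mathbb H^2$. Hence $\mathcal E=\mathcal C^s/J$ has the same description as $\mathcal C^s$, with $T_\sigma$ in place of $\hat T_\sigma$.

A cusp $\xi\in\partial\mathbb H^2$ determines a vertex $\xi_\sigma$ of each $T_\sigma$, compatibly with the collapse maps. The *ladder* $\Lambda(\xi,\eta)$ is the subgraph of $\mathcal E$ spanned by the vertices $(c,v)$ with $v\in[\xi_c,\eta_c]$. Ladders in $\mathcal C^s$ are defined in the same way, using cusps over $\infty$.

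**Lemma 3.1.** *Ladders are isometrically embedded, in both $\mathcal E$ and $\mathcal C^s$. Each horizontal edge of a ladder has a witness in $[\xi_\sigma,\eta_\sigma]$.*

*Proof.* Collapse maps preserve medians. Therefore $(c,v)\mapsto(c,\operatorname{median}(\xi_c,\eta_c,v))$ is a retraction onto the ladder that sends edges to edges or vertices. Applying the same median operation to a witness proves the second claim. ∎

**Lemma 3.2.** *Every ladder in $\mathcal E$ is isomorphic to a ladder in $\mathcal C^s$. In particular, ladders in $\mathcal E$ are uniformly hyperbolic.*

*Proof.* If $\xi=\eta$, the ladder is a copy of $\mathcal B$, and so is the ladder of any lift of $\xi$. Otherwise let $\gamma\subset\mathbb H^2$ be the geodesic from $\xi$ to $\eta$, and let $\gamma_\delta$ be the equidistant curve at distance $\delta$ to its left. Only finitely many cone points lie within distance $1$ of $\gamma$. So for small $\delta>0$, the curve $\gamma_\delta$ misses the cone points. It lifts to the universal cover of $S$, with endpoints $\hat\xi,\hat\eta$ independent of $\delta$.

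Fix $\sigma$ and realize its curves by geodesics in $\mathcal O$. The exception is a curve bounding a disk with exactly two cone points, which we realize as the boundary of a thin neighborhood of the geodesic arc between them. Take these neighborhoods thin enough, and then $\delta$ small enough. Then $\gamma_\delta$ crosses each line of the preimage of $\sigma$ at most once, so it traces the geodesic $[\xi_\sigma,\eta_\sigma]$ in $T_\sigma$.

The lift of $\gamma_\delta$ traces a path in $\hat T_\sigma$ that maps to this geodesic edge by edge. Thus $[\hat\xi_\sigma,\hat\eta_\sigma]\to[\xi_\sigma,\eta_\sigma]$ is an isomorphism for every $\sigma$. By the second claim of Lemma 3.1, $\Lambda(\hat\xi,\hat\eta)\to\Lambda(\xi,\eta)$ is an isomorphism of graphs. ∎

**Proposition 3.3.** *The graph $\mathcal E$ is hyperbolic.*

*Proof.* One side of each curve contains $\infty$. So each vertex $x$ is equal or adjacent to a vertex $x'=(c,\xi(x)_c)$ for some cusp $\xi(x)$. Let $\mathcal L(x,y)$ be a geodesic of $\Lambda(\xi(x),\xi(y))$ from $x'$ to $y'$, extended to $x$ and $y$. The diameter condition of Theorem 2.2 follows from Lemma 3.1.

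Let $x,y,z$ have cusps $\xi,\eta,\zeta$, and let $m_\sigma$ be the median of $\xi_\sigma,\eta_\sigma,\zeta_\sigma$. The vertices $(c,m_c)$ span a copy $\Sigma$ of $\mathcal B$. It is isometrically embedded because $\mathcal E\to\mathcal B$ is 1-Lipschitz.

Let $\Lambda_\xi$ be spanned by the segments $[\xi_c,m_c]$, and define $\Lambda_\eta$ and $\Lambda_\zeta$ likewise. A witness in $[\xi_\sigma,\eta_\sigma]$ lies on one side of $m_\sigma$. Hence $\Lambda(\xi,\eta)$, including its edges, is the union of $\Lambda_\xi$ and $\Lambda_\eta$ along $\Sigma$.

Choose a shortest path $\alpha_x$ in $\Lambda_\xi$ from $x'$ to $\Sigma$, with endpoint $\bar x$, and do the same for $y$ and $z$. Then $\alpha_x$ is also a shortest path to $\Sigma$ in both $\Lambda(\xi,\eta)$ and $\Lambda(\xi,\zeta)$.

The geodesic from $x'$ to $y'$ meets $\Sigma$. By Lemma 3.2 and the usual property of nearest-point projections to quasiconvex sets, it passes uniformly close to $\bar x$ and $\bar y$. So it lies at uniformly bounded Hausdorff distance from $\alpha_x\cup[\bar x,\bar y]\cup\alpha_y$, where $[\bar x,\bar y]\subset\Sigma$. The same holds for the other two pairs. Since the triangle $\bar x\bar y\bar z$ is uniformly slim in $\Sigma\cong\mathcal B$, Theorem 2.2 applies. ∎

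### 3.2. Comparison with $C_{parab}$

*Proof of Theorem B in type $D_n$.* Let $\mathcal D$ be the subgraph of the curve graph of $S-\{p\}$ spanned by $\mathcal C^s$ and the curves enclosing exactly $p$ and $\infty$. No two of the added curves are adjacent, and the link of each maps isomorphically onto $\mathcal B$. Thus $\mathcal D/J$ is obtained from $\mathcal E$ by coning off isometrically embedded copies of $\mathcal B$. It is hyperbolic by Proposition 3.3 and Theorem 2.3.

Let $M_B\subset M_D$ be the projectivized complements of types $B_n$ and $D_n$, with fundamental groups $G_B$ and $G_D$. Setting $c_i=z_i^2$ and $p=0$ identifies $G_B$ with a finite-index subgroup of the mapping class group of $S-\{p\}$. By [CC], $C_{parab}(B_n)$ is the curve graph of this surface. Curves enclosing $k+1$ of the $c_i$ have type $A_k$, and curves enclosing $p$ and $k$ of the $c_i$ have type $B_k$. So $\mathcal D$ omits exactly the curves of type $B_1$.

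The kernel of the surjection $G_B\to G_D$ is generated by the meridians of the hyperplanes $z_i=0$. These are the squares of the point pushes around the punctures $c_i$, so the kernel is $J$. Hence $G_D$ acts on $\mathcal D/J$ with finitely many orbits of edges. The vertex stabilizers are the images of the $G_B$-stabilizers of curves in $\mathcal D$.

The root subspaces of $B_n$ of types $A_k$ $(k\ge1)$ and $B_k$ $(k\ge3)$ are exactly the root subspaces of $D_n$. Let $R$ be a proper one. In either arrangement, Theorem 2.4 identifies the corresponding stabilizer with the fundamental group of the normal circle bundle over the open stratum of $\partial_R$. The bundle for $B_n$ is the restriction of the bundle for $D_n$ to a Zariski open subset. So the stabilizer in $G_B$ maps onto the stabilizer in $G_D$.

It remains to consider a curve of type $B_2$. Its stabilizer has a finite-index subgroup that is a product of two groups, supported inside and outside the curve. The first fixes a curve of type $B_3$, since $n\ge4$. The second fixes a curve of type $A_1$. By the previous paragraph, the image of this stabilizer has bounded orbits in $C_{parab}(D_n)$. Lemma 2.1 now shows that $C_{parab}(D_n)$ is quasi-isometric to $\mathcal D/J$. ∎

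## 4. Model cones

### 4.1. Flat cones

A *marked sphere* $Z$ is an oriented 2-sphere with a cone metric of curvature $1$ and finitely many marked points. We require at least three marked points, including all the singular points. We call $Z$ *dense* if every point is within $\pi/2$ of a marked point.

Let $Z^\circ$ be the complement of the marked points. Pull back the bundle $\mathbb C^2-\{0\}\to\mathbb P^1$ by the developing map $\widetilde{Z^\circ}\to\mathbb P^1$. Pass to the universal cover, give it the flat metric induced from $\mathbb C^2$, and let $Y_Z$ be the completion. Similarly, let $Y_0$ be the completed universal cover of $\mathbb C-\{0\}$.

These spaces are Euclidean cones. Each has a developing map to $\mathbb C^2$ or $\mathbb C$, and an action of $\mathbb C$ lifting multiplication by $e^\tau$. Away from its apex, $Y_Z$ is locally $\mathbb C^2$ or $\mathbb C\times Y_0$. In the second case the radial direction lies in the factor $\mathbb C$.

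**Lemma 4.1.** *If $Z$ is dense, then $Y_Z$ is CAT$(0)$.*

*Proof.* We use the following part of [PP, Theorem 8.1]. Let $\Sigma$ be a spherical polyhedral 3-manifold with an isometric $\mathbb R$-action whose orbits are geodesics. If every point is within $\pi/4$ of the singular locus, then the completed universal cover of the regular locus is CAT$(1)$.

Replace $Z$ by a finite cover, branched only at marked points, in which every marked point is singular. This does not change $Y_Z$. Take a circle bundle $\Sigma\to Z$ with fibers of length $\frac12\operatorname{Area}(Z)$ and a connection form $\eta$ whose curvature is half the area form. With the metric $\frac14g_Z+\eta^2$, it is locally the Hopf fibration of the unit 3-sphere, with cone singularities along the marked fibers.

The quoted theorem applies to $\Sigma$. The space $Y_Z$ is the Euclidean cone over the resulting CAT$(1)$ space. ∎

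**Lemma 4.2.** *A marked sphere of area at most $2\pi$ is dense.*

*Proof.* Otherwise there is a local isometry $f:D\to Z^\circ$, where $D\subset\mathbb S^2$ is an open disk of radius slightly greater than $\pi/2$. Since $D$ has area greater than $2\pi$, the map $f$ is not injective. So there is a rotation $\rho\neq1$ such that $f\rho=f$ on an open subset of $D\cap\rho^{-1}D$. This intersection is connected, so the identity holds on all of it. It also contains one of the two antipodal fixed points of $\rho$. Near that point $f$ is not injective, a contradiction. ∎

### 4.2. Complex hyperbolic cones

A *model cone* is a product $Y=\mathbb C^d\times Y_1\times\dots\times Y_k$, where each $Y_i$ is $Y_0$ or is $Y_Z$ for a dense $Z$. It is CAT$(0)$ and has a developing map to some $\mathbb C^m$. Give the unit ball $\mathbb B\subset\mathbb C^m$ its complex hyperbolic metric, with curvature in $[-4,-1]$. Pull this metric back to the regular part of the open unit ball of $Y$, and call the completion $\mathbb B(Y)$.

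The next proposition adapts Allcock's theorem on branched covers of Riemannian manifolds [All13]. Our cones need not be such covers, so we give a proof.

**Proposition 4.3.** *The space $\mathbb B(Y)$ is CAT$(-1)$.*

*Proof.* Let $o$ be the apex and let $r=d(o,\cdot)$. On the regular part, the metric is
$$dr^2+\sinh^2r\,(g+\sinh^2r\;\eta^2),$$
where $g$ is the metric on the unit sphere of $Y$ and $\eta$ is the Hopf form. Three facts follow.

- Rays from $o$ are geodesics, and the dilation $\delta_t:r\mapsto tr$ is $t$-Lipschitz for $t\le1$.
- Near $o$ the metric is bilipschitz to that of $Y$, with constant tending to $1$. So a geodesic through $o$ makes angle $\pi$ there.
- If $\angle$ denotes the angle at the apex of $Y$, then
$$\cosh d(y,q)\ge\cosh r(y)\cosh r(q)-\sinh r(y)\sinh r(q)\cos\angle(y,q).\tag{1}$$

Let $F\subset\mathbb B(Y)$ be the ball of the factor $\mathbb C^d$. An element of $U(d,1)$ acts on the remaining coordinates of $\mathbb B$ by a nowhere zero scalar function on $F$, so it lifts to $\mathbb B(Y)$. Thus any point of $F$ can serve as the apex.

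Every point outside $F$ has a neighborhood isometric to a neighborhood of the apex in some $\mathbb B(Y')$ with larger $d$. We use descending induction on $d$, starting from $\mathbb B$ itself. So we may assume that $\mathbb B(Y)-F$ is locally CAT$(-1)$.

**Step 1: geodesics.** Put $\ell(y,z)=\min_{f\in F}\bigl(d(y,f)+d(f,z)\bigr)$, and take the apex to be a minimizer. If $d(y,z)=\ell$, then two rays form a geodesic from $y$ to $z$.

Suppose $d(y,z)<\ell$, and call a path from $y$ to $z$ *short* if its length is less than $\ell$. A path of length at most $\ell'<\ell$ stays at distance at least $(\ell-\ell')/2$ from $F$.

Given a short path $c$, use [BH, II.4.3] to deform the constant path at $y$ through local geodesics $g_u$ from $y$ to $c(u)$, with $|g_u|\le|c|_{[0,u]}|$. The path $g_u$ followed by the rest of $c$ has length at most $|c|$. So all the $g_u$ stay in a complete subset of $\mathbb B(Y)-F$, and the deformation continues to the end of $c$. It yields a local geodesic $g(c)$ that is no longer than $c$. As in the proof of the Cartan–Hadamard theorem, $g(c)=c$ when $c$ is a local geodesic, and $g(c)$ is unchanged by homotopies through paths of length at most $\ell'<\ell$.

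Any two short paths $c,c'$ are related by such a homotopy. Indeed, the path $[y,\delta_ty]\cdot\delta_tc\cdot[\delta_tz,z]$ has length at most $(1-t)\ell+t|c|$, and similarly for $c'$. For small $t$, interpolate between $\delta_tc$ and $\delta_tc'$ along geodesics of the CAT$(0)$ space $Y$. This gives paths of length at most $(1+o(1))\,t\max(|c|,|c'|)<t\ell$.

Hence there is exactly one short local geodesic, and it is minimizing.

**Step 2: comparison.** It suffices to show that $f(s)=\cosh d(y,\gamma(s))$ satisfies $f''\ge f$ distributionally, for every point $y$ and unit-speed geodesic $\gamma$. For this it is enough to find, near each $p=\gamma(0)\ne y$, a function $\beta\le f$ with $\beta(0)=f(0)$ and $\beta''\ge\beta$.

Suppose first that $d(y,p)<\ell(y,p)$. By Step 1 and [BH, II.4.3], the geodesics from $y$ to points near $p$ avoid $F$ and vary continuously. Alexandrov's patchwork [BH, II.4.9] gives, for small $s\ge0$,
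$$f(\pm s)\ge\cosh d(y,p)\cosh s-\sinh d(y,p)\sinh s\cos\theta_\pm ,$$
where $\theta_++\theta_-\ge\pi$. The right side is a suitable $\beta$. If instead $p\in F$, the same inequality follows from (1) with apex $p$.

In the remaining case $p\notin F$ and $d(y,p)=a+b$, where $a=r(y)$ and $b=r(p)>0$. If $a>0$, then $\angle(y,p)=\pi$, so $\angle(y,q)\ge\pi-\angle(p,q)$ for all $q$. Apply (1) to the pairs $(y,q)$ and $(p,q)$ with $q=\gamma(s)$, and add with weights $\sinh b$ and $\sinh a$. This gives
$$f(s)\sinh b\ \ge\ \sinh(a+b)\cosh r(\gamma(s))-\sinh a\cosh s,$$
with equality at $s=0$. The same holds trivially if $a=0$. So it is enough to show that $\varphi=\cosh(r\circ\gamma)$ satisfies $\varphi''\ge\varphi$ near $0$.

In the local model at $p$, the two halves of $\gamma$ are rays. They develop to geodesics of $\mathbb B$, and $r$ is the distance from $0$ in $\mathbb B$. So $\varphi''\ge\varphi$ on each side of $0$. The two rays make angle $\pi$, so their components in the Euclidean factor of the local model are opposite. The direction from $p$ to $o$ lies in that factor. Hence the one-sided derivatives of $\varphi$ agree at $0$, and the inequality holds across $0$. ∎

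## 5. The Dunkl metric at the boundary

From now on the type is $E_6$, $F_4$, $H_3$ or $H_4$.

### 5.1. The metric

Put $\kappa_R=\kappa h_R/2$. Summing over the positive roots in $R$ gives $\kappa\sum\pi_\alpha=\kappa_R\pi_R$. On the complement of the mirrors in $V$, consider the integrable system
$$d\Phi=\kappa\sum_{\alpha>0}\frac{d\alpha(z)}{\alpha(z)}\,\pi_\alpha\,\Phi .$$
For a fundamental solution $\Phi$, the multivalued map $f=\Phi^{-1}z$ satisfies
$$df=(1-\kappa_V)\Phi^{-1}dz.\tag{2}$$

**Theorem 5.1** ([CHL, Theorem 3.1 and the computation of the hyperbolic exponent in Section 3]). *Suppose $0<\kappa<1$ and $1<\kappa_V<m_2$, where $m_2$ is the second smallest exponent of $W$. Then the monodromy preserves a Hermitian form $\psi$ of signature $(n-1,1)$ with $\psi(f,f)<0$. Thus $\operatorname{dev}=[f]$ is a local biholomorphism from $\widetilde M$ to the ball $\mathbb B$ of negative lines. It induces a $W$-invariant complex hyperbolic metric on $M$.*

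We take $\kappa=1/2$. For $E_6,F_4,H_3,H_4$, the pairs $(\kappa_V,m_2)$ are $(3,4)$, $(3,5)$, $(\frac52,5)$, $(\frac{15}2,11)$, so the theorem applies. The proper root subspaces have the following types.

| Type of $R$ | $A_1$ | $A_2$ | $A_3,B_2$ | $A_4,I_2(5)$ | $A_5,D_4,B_3$ | $D_5$ | $H_3$ |
|---|---|---|---|---|---|---|---|
| $\kappa_R$ | $1/2$ | $3/4$ | $1$ | $5/4$ | $3/2$ | $2$ | $5/2$ |

Call $R$ and $\partial_R$ *small*, *critical* or *large* according as $\kappa_R<1$, $\kappa_R=1$ or $\kappa_R>1$. The space $V$ is large. Inspection of the four diagrams gives three facts.

- **(a)** Small subspaces have dimension at most two. Large subspaces have codimension at most two.
- **(b)** Two nested subspaces that are not small are comparable, since their dimensions add up to at least $n$. In particular, distinct critical divisors are disjoint.
- **(c)** The only proper large $R$ with $\kappa_R\in\mathbb Z$ are those of type $D_5$ in $E_6$. They have codimension one.

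### 5.2. Local form of the developing map

The next two lemmas are in the spirit of the local analysis in [CHL, Section 2]. We prove the exact statements we need. In the charts of Section 2.3, the system has logarithmic poles, with residue $\kappa_R\pi_R$ along $\partial_R$.

**Lemma 5.2.** *The monodromy around a critical divisor fixes no point of $\mathbb B$. The monodromy around any other boundary divisor is diagonalizable.*

*Proof.* Work at a generic point of $\partial_R$ and write $t=t_R$. The normal form at a regular singularity is $\Phi=Ut^{\kappa_R\pi_R}t^\nu$. Here $U$ is holomorphic and invertible, and it commutes with $\pi_R$ at $t=0$. The constant map $\nu$ kills $R$, has image in $R$, and vanishes unless $\kappa_R\in\mathbb Z$. So only $\kappa_R=1$ and $\kappa_R=2$ need attention.

Put $g=U^{-1}z$, and let $g_R$ be its component in $R$. Equation (2) gives
$$(t\partial_t-\kappa_R)g_R=t^{\kappa_R}\nu g+(1-\kappa_V)\,t\,\pi_RU^{-1}u_R.$$

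If $\kappa_R=1$, the left side has no term linear in $t$, which forces $\nu\ne0$. The monodromy is then a nontrivial unipotent. A $\psi$-unitary map with a negative eigenvector is diagonalizable, so there is no fixed point in $\mathbb B$.

If $\kappa_R=2$, then $g_R=tc+O(t^2)$, where $c=(\kappa_V-1)U^{-1}u_R|_{t=0}$. Hence $tf\to c$ as $t\to0$ in a sector. By (2), the derivative of $c$ in the $u_R$-directions is $(1-\kappa_V)U^{-1}du_R$. So $[c]$ is a nonconstant holomorphic map to the closed ball. By the maximum principle it lands in $\mathbb B$. The monodromy fixes $c\in R$, so it is diagonalizable. ∎

Now let $x\in\overline M-M$ lie on no critical divisor, and let $\mathcal N$ be its nested set. By (b), $\mathcal N$ has a smallest large member $L$. The *blocks* at $x$ are the maximal members of $\mathcal N$ properly contained in $L$, together with $L^\perp$ if $L\neq V$. By (a), every block has dimension one or two.

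**Lemma 5.3.** *Near $x$ there are holomorphic coordinates $w\in\mathbb C^d$, $t_K$ for each block $K$, and $y_K$ for each two-dimensional block, with the following property. After identifying $\mathbb B$ with the unit ball in $\mathbb C^d\oplus\bigoplus_K\mathbb C^{\dim K}$,*
$$\operatorname{dev}=\bigl(w,\ (t_K^{a_K}\phi_K)_K\bigr),\qquad \phi_K=1\ \text{ or }\ \phi_K=(1,y_K^{b_K}).\tag{3}$$
*Here $a_K>0$, and $\{t_K=0\}$ is $\partial_K$, or $\partial_L$ when $K=L^\perp$. If $\{y_K=0\}$ is a boundary divisor $\partial_R$, then $b_K=|1-\kappa_R|$. Otherwise $b_K=1$.*

*Proof.* The local monodromies commute, and they are diagonalizable by Lemma 5.2. We may therefore take $\Phi=U\prod t_R^{\kappa_R\pi_R}$, with $U$ holomorphic and invertible. To see this, note that parallel transport lifts the rotations of the $t_R$ to holomorphic bundle automorphisms. On each joint eigenbundle of the monodromy, this action is a character times an action of a compact torus. Averaging linearizes it on a slice $u=\text{const}$, and parallel transport in $u$ extends the frame. At $t=0$ the map $U$ commutes with the residues, so it preserves each $V_R$.

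**Leading terms.** Write $U^{-1}z=\sum g_R$ with $g_R\in V_R$. For $R\ne V$, equation (2) gives
$$(t_R\partial_{t_R}-\kappa_R)g_R=(1-\kappa_V)(U^{-1}\pi_Rz)_R .$$
The right side is divisible by $s_R$. Comparing Taylor coefficients shows that $g_R$ is too. This is immediate if $\kappa_R\notin\mathbb Z$, and in the case $\kappa_R=2$ we have $s_R=t_R$ by (c).

Write $g_R=s_Rc_R$. At $t=0$, the vector $c_R$ is a nonzero multiple of $U^{-1}u_R$, and this also holds for $R=V$. Thus
$$f=\sum_R\sigma_Rc_R,\qquad\sigma_R=\prod_{R\subseteq R'\ne V}t_{R'}^{1-\kappa_{R'}}.$$

**New coordinates.** Take determinants in (2), using the variables $\log t_R$, the $u_R$, and the scaling of $z$. The Jacobian of $f$ is then $\prod\sigma_R^{\dim V_R}$ times a unit. Divide the $V_R$-rows by $\sigma_R$ and set $t=0$. The columns for the $\log t_R$ and the scaling span $\bigoplus\mathbb Cc_R$. Hence $u\mapsto([c_R])_R$ is a local biholomorphism.

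We use the $[c_R]$ as new coordinates $u_R$. Since each $1-\kappa_R$ is nonzero, we can absorb the remaining scalar factors by multiplying the $t_R$ by units. Then $\operatorname{dev}=[\sum\sigma_Ru_R]$.

**The limit point.** For $R\ne L$, the ratio $\sigma_R/\sigma_L$ is a nonconstant monomial with positive exponents. So $\operatorname{dev}$ tends to $o=[u_L(x)]$ at $x$. The closed ball contains a nonconstant holomorphic disk through $o$. If $L$ contains a block $K$, take $\tau\mapsto[u_L+\tau u_K]$. Otherwise $\dim V_L\ge2$, and we vary $u_L$. By the maximum principle, $o\in\mathbb B$.

**Orthogonality.** The local monodromy acts on each $V_R$ by a character. By (c), these characters are distinct, except for the pair $V_V,V_R$ with $R$ of type $D_5$. So all other pairs are $\psi$-orthogonal.

In the exceptional case $V_R$ is nondegenerate, because it either contains $u_L(x)$ or is orthogonal to it. Replace the line $V_V$ by the $\psi$-orthogonal complement of $V_R$ in $V_V\oplus V_R$. Since $\sigma_V=t_R\sigma_R$, this changes $c_R$ only by a multiple of $t_R$, and we repeat the coordinate change.

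Finally, take the affine hyperplane containing $u_R$ to be $\psi$-orthogonal to $u_R(x)$, and put $w=u_L-u_L(x)$. Divide by $\sigma_L$. Each $V_R$ with $R\ne L$ lies in exactly one block, and each block contains one or two of them. Grouping the terms by blocks and rescaling the coordinates gives (3). ∎

### 5.3. Cone neighborhoods

The closed stratum on which all the $t_K$ vanish is a product $\overline M'\times\prod_K\mathbb P(K)$. Let $Z=\{x'\}\times\prod\mathbb P(K)$ be the fiber through $x$. The point $x'$ lies in the open part $M'$ of $\overline M'$. So $Z$ misses the critical divisors, and all its points have the same blocks. When $\dim K=2$, mark the points of $\mathbb P(K)$ cut out by mirrors.

**Proposition 5.4.** *Each $\mathbb P(K)$ with $\dim K=2$ is naturally a dense marked sphere. Let $Y$ be the product of $\mathbb C^d$, the cones $Y_{\mathbb P(K)}$, and one copy of $Y_0$ for each one-dimensional block. Then $Z$ has arbitrarily small neighborhoods $\mathcal U$ such that each component of the preimage of $\mathcal U\cap M$ in $\widetilde M$ is isomorphic, as a Riemannian manifold, to the regular part of a ball about the apex of $\mathbb B(Y)$.*

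*Proof.* Formula (3) extends each branch of $\operatorname{dev}$ to a holomorphic map on the stratum near $Z$. Since $Z$ is compact and simply connected, this map is constant on $Z$. By dimension, $Z$ is therefore $\{w=0,\ t_K=0\text{ for all }K\}$ in each chart.

The summand $\mathbb C^{\dim K}$ is the orthogonal complement of the image of $\{t_K=0\}$. So on overlapping charts along $Z$, the expressions (3) differ by a unitary map preserving every summand. It follows that the new $y_K$, and the ratio of the new $t_K$ to the old, depend only on the old $y_K$.

In particular, the $y_K$ split the tangent bundle of $Z$ into line bundles. A product of projective lines has only one such splitting, because there are no nonzero maps between the standard summands. The divisors $y_K=0$ at marked points then show that $y_K$ is a coordinate on the factor $\mathbb P(K)$. The maps $[\phi_K]$ make this factor a marked sphere, with cone angles $2\pi b_K$.

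For small $\epsilon$, the sets $\{|\operatorname{dev}|<\epsilon\}$ glue to a neighborhood $\mathcal U$ that fibers over $Z$ by the coordinates $y_K$. By (3), the universal cover of $\mathcal U\cap M$ is the regular part of the $\epsilon$-ball in $Y$.

Next we check that $\mathcal U\cap M$ is $\pi_1$-injective in $M$. The normal torus bundle over the open stratum fibers over $M'$, and $\mathcal U\cap M$ is homotopy equivalent to a fiber. The space $M'$ is a projectivized simplicial arrangement complement, so it is aspherical [Del]. Hence the fiber is $\pi_1$-injective in the torus bundle, which is $\pi_1$-injective in $M$ by Theorem 2.4.

It remains to check density. There are four kinds of two-dimensional block. By Gauss–Bonnet, the area is $2\pi\bigl(2+\sum(b-1)\bigr)$.

| Block | Divisors at the marked points, with their values of $b$ | Area |
|---|---|---|
| $A_2$ | three $A_1$ $(\frac12)$ | $\pi$ |
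| $A_4^\perp$ in $E_6$ | one $A_1$ $(\frac12)$, one $A_5$ $(\frac12)$, two $D_5$ $(1)$ | $2\pi$ |
| $I_2(5)^\perp$ in $H_4$ | five $A_1$ $(\frac12)$, five $H_3$ $(\frac32)$ | $4\pi$ |
| $D_4^\perp$ in $E_6$ | three $D_5$ $(1)$ | $4\pi$ |

To obtain the counts in $E_6$, sort the positive roots outside a standard $L$ by their coefficients on the two omitted simple roots. This gives $26=1+5+10+10$ for $A_4$ and $24=8+8+8$ for $D_4$. In $H_4$ there are $55$ positive roots outside $L$. Each $H_3$ accounts for ten of them and each $A_1$ for one, and at most five are orthogonal to $L$. This forces five of each.

The first two spheres are dense by Lemma 4.2.

For the third, take the reflection in a root orthogonal to $L$. It fixes $L$ pointwise, so it preserves $Z$ and acts on $\mathbb P(L^\perp)$ as an orientation-preserving isometric involution. One of its two fixed points is its own mirror. The other is one of the five $H_3$ points, because five is odd. So the quotient is a marked sphere of area $2\pi$. It is dense by Lemma 4.2, and hence so is $\mathbb P(L^\perp)$.

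The fourth is a round sphere with three marked points. By (3), its metric is locally constant as $Z$ varies in the complement of the critical divisors in $\partial_L$. That complement is connected, so the metric is invariant under the stabilizer of $L$ in $W$.

The longest element of each $D_5$ containing $L$, taken in a simple system extending one of $L$, preserves $L$ and acts on $L^\perp$ as a reflection. It fixes the corresponding marked point and swaps the other two. So the three points are permuted by a group of rotations isomorphic to $S_3$. They are therefore equally spaced on a great circle, and the sphere is dense. ∎

## 6. A hyperbolic graph

By (b), we may choose the neighborhoods $N_R$ of critical divisors to have disjoint closures.

**Lemma 6.1.**

1. *The length of a meridian of $\partial_R$ tends to zero uniformly as its base point approaches $\partial_R$.*
2. *No Cauchy sequence in $\widetilde M$ projects to a sequence accumulating on a critical divisor.*
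3. *There are $\varepsilon>0$ and a compact set $C\subset M$ such that the $\varepsilon$-ball about each point of $M-C$ lies in some $N_R$.*

*Proof.* For (1), apply the Schwarz lemma to the punctured $t_R$-disks in finitely many charts covering $\partial_R$.

Let $R$ be critical. On $N_R\cap M$ define
$$\rho(x)=d_{\mathbb B}(\operatorname{dev}\tilde x,\operatorname{dev}\tau_P\tilde x),\qquad\tilde x\in N_P\text{ a lift of }x.$$
This function is well defined and is 2-Lipschitz along paths. It tends to $0$ at $\partial_R$ by (1).

The same formula defines $\rho$ on a slightly larger regular neighborhood. By Lemma 5.3 it extends continuously over the compact frontier of $N_R$ in $\overline M$, and by Lemma 5.2 it is positive there. So $\rho\ge\rho_0>0$ on the frontier. Hence the $\rho_0/4$-ball about any point sufficiently near $\partial_R$ lies in $N_R$.

A Cauchy sequence as in (2) would thus eventually lie in a single $N_P$. Its image in $\mathbb B$ would converge to a point fixed by the monodromy of $\tau_P$. This contradicts Lemma 5.2.

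For (3), by compactness it suffices to find a radius that works near each point of $\overline M-M$. We have just done this on critical divisors. At any other point, $Z$ lies in some $\partial_R$ with $R\neq V$, and we apply Proposition 5.4 with $\mathcal U\subset N_R$. ∎

**Proposition 6.2.** *The completion $X$ of $\widetilde M$ is CAT$(-1)$.*

*Proof.* Take a Cauchy sequence with no limit in $\widetilde M$. A subsequence projects to a sequence converging to a point of $\overline M-M$. By Lemma 6.1, this point lies on no critical divisor. By Proposition 5.4, the sequence converges to the apex of a cone neighborhood. So $X$ is locally CAT$(-1)$ by Proposition 4.3.

Small balls in these cones are contractible, and their regular parts are connected and dense. Hence every loop in $X$ can be pushed into $\widetilde M$, and $X$ is simply connected. The Cartan–Hadamard theorem [BH, II.4.1] completes the proof. ∎

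*Proof of Theorem C and the remaining cases of Theorem B.* Decrease $\varepsilon$ so that the closed $\varepsilon$-neighborhood of $C$ is compact, and so that nontrivial elements of $G$ move points over $C$ by more than $\varepsilon$. For each vertex $P$ of $C_{parab}$, put
$$X_P=\{x\in X: d(x,\tau_Px)\le\varepsilon/2\}.$$
This set is nonempty by Lemma 6.1 and convex by Proposition 6.2. Also $gX_P=X_{gP}$ for $g\in G$. Let $\hat X$ be obtained from $X$ by coning off all the $X_P$. It is hyperbolic by Theorem 2.3.

Send each $P$ to the cone point over $X_P$. This map $C_{parab}\to\hat X$ is coarsely Lipschitz, since there are finitely many $G$-orbits of edges. It is coarsely surjective, since by Lemma 6.1(1) the points of $\widetilde M$ outside every $X_P$ lie over a compact subset of $M$. It remains to construct a coarsely Lipschitz left inverse.

Define a $G$-equivariant map $\theta$ from $\widetilde M$ to the vertices of $C_{parab}$ as follows. If $x$ does not lie over $C$, use Lemma 6.1(3) to choose $\theta(x)$ with $B(x,\varepsilon)\subset N_{\theta(x)}$. Over $C$, let $\theta$ be constant on a relatively compact fundamental domain. The $N_P$ are locally finite in $\widetilde M$, so $\theta$ takes finitely many values on each compact set.

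Suppose $d(x,y)<\varepsilon$. If neither point lies over $C$, then $N_{\theta(x)}$ meets $N_{\theta(y)}$, so $\theta(x)$ and $\theta(y)$ are equal or adjacent by Theorem 2.4. Otherwise their distance is uniformly bounded by cocompactness. So $\theta$ is coarsely Lipschitz. Extend it to $X$ by choosing, for each new point, a point of $\widetilde M$ within $\varepsilon/8$.

Finally, let $x\in\widetilde M$ be within $\varepsilon/8$ of $X_P$, and put $Q=\theta(x)$. Then $d(x,\tau_Px)<\varepsilon$, so $x$ does not lie over $C$ and $\tau_Px\in N_Q$. Distinct $G$-translates of $N_Q$ are disjoint, so $\tau_P$ fixes $Q$. Thus a nonzero power of $z_P$ commutes with $z_Q$, and $Q$ is equal or adjacent to $P$.

It follows that $\theta$ extends to a coarsely Lipschitz map $\hat X\to C_{parab}$ that sends the cone point over $X_P$ to $P$. Therefore $C_{parab}$ is quasi-isometric to $\hat X$, and is hyperbolic. ∎
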